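\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}

\title{Penalty Learning and\\ Ratio-Preserving Reductions in Dynamic Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce fully dynamic maximum weight matching (MWM) in general graphs to fully dynamic maximum cardinality matching in bipartite graphs, at every approximation ratio. An $\alpha$-approximate algorithm for the second problem becomes an $(\alpha-\eps)$-approximate algorithm for the first. The update time grows by a factor that does not depend on the size of the graph. This factor is $\poly(1/\eps)$ if $\alpha\ge 1-O(\eps)$ or the weights are small, and it is never more than $2^{O(1/\eps)}$. Previously, a loss of only $\eps$ in general graphs was known only for $\alpha$ close to $1$. For arbitrary $\alpha$ the best reduction, due to Bernstein--Dudeja--Langley (STOC 2021), gave ratio $(2/3-\eps)\alpha$ with overhead $\eps^{-O(1/\eps)}\log n$. For constant $\alpha<1$ we show that overhead $2^{\Omega(1/\eps)}$ is necessary for a natural class of reductions that includes ours.

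As applications, we beat ratio $1/2$ for fully dynamic MWM in general graphs with arbitrarily small polynomial update time, and we give an incremental $(1-\eps)$-approximate MWM algorithm for general graphs with $\poly(1/\eps)$ amortized update time. The main tool is a ``penalty learning lemma'', which enforces the odd-set constraints by changing the weights of a sparse set of edges.
\end{abstract}

\section{Introduction}

A \emph{matching} is a set of edges no two of which share an endpoint. The \emph{maximum cardinality matching (MCM)} problem asks for a matching with as many edges as possible. The \emph{maximum weight matching (MWM)} problem asks for one of largest total weight; we take all weights to lie in $[1,W]$ with $W=\poly(n)$, where $n$ is the number of vertices. A matching is \emph{$\alpha$-approximate} if it achieves an $\alpha$ fraction of the optimum. New matching algorithms usually appear first for unweighted bipartite graphs. Weights and odd cycles are added later, one algorithm at a time, and sometimes with a worse ratio. This paper gives a single transformation that adds both in the dynamic setting.

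\paragraph{Dynamic Weighted Matching}
A dynamic algorithm has to keep an approximate matching while edges are inserted and deleted (\emph{fully dynamic}), only inserted (\emph{incremental}), or only deleted (\emph{decremental}). In the fully dynamic model the known update times depend sharply on the ratio. They range from polylogarithmic at $1/2$, through $m^{1/4}$ near $2/3$, to about $\sqrt m$ near $1$, where $m$ is the number of edges; see \cite{BK22} for this trade-off. It therefore matters which ratios a reduction accepts.

The early reductions accept every $\alpha$. Stubbs and Williams \cite{SW17} lose a factor $1/2$. Bernstein, Dudeja and Langley \cite{BDL21} combine the unfolding of \cite{KLST01} with the weight reduction of Gupta and Peng \cite{GP13}. They lose a factor $1-\eps$ in bipartite graphs and $2/3-\eps$ in general graphs, with overhead $\eps^{-O(1/\eps)}\log n$.

Bernstein, Chen, Dudeja, Langley, Sidford and Tu \cite{BCDLST25} brought the overhead down to $\poly(1/\eps)$, but only for $\alpha=1-\eps$, and still with ratio $2/3-O(\eps)$ in general graphs. They posed two problems: to remove the factor $2/3$, even at a cost exponential in $1/\eps$, and to handle every $\alpha$ with small overhead. All later progress we know of concerns $\alpha$ close to $1$. Chen \cite{Che26a} improved the polynomial for bipartite graphs. Bernstein and Chen \cite{BC26} removed the factor $2/3$ when $\alpha=1-\poly(\eps)$, and named a low-loss reduction for every $\alpha$ in general graphs as the ideal result. Most recently, Chen \cite{Che26b} made the reduction for $\alpha$ close to $1$ deterministic and much faster. Table~\ref{tab:prior} collects these results.

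\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\hline
Reference & MCM ratio & Weighted graph & MWM ratio & Overhead\\
\hline
\cite{SW17} & any $\alpha$ & general & $(1/2-\eps)\alpha$ & $\poly(\log n,1/\eps)$\\
\cite{BDL21} & any $\alpha$ & bipartite & $(1-\eps)\alpha$ & $\eps^{-O(1/\eps)}\log n$\\
\cite{BDL21} & any $\alpha$ & general & $(2/3-\eps)\alpha$ & $\eps^{-O(1/\eps)}\log n$\\
\cite{BCDLST25,Che26a} & $1-\widetilde\Theta(\eps)$ & bipartite & $1-\eps$ & $\poly(1/\eps)$\\
\cite{BCDLST25} & $1-\widetilde\Theta(\eps)$ & general & $2/3-\eps$ & $\poly(1/\eps)$\\
\cite{BC26} & $1-\poly(\eps)$ & general & $1-\eps$ & $\poly(\log n,1/\eps)$\\
\cite{Che26b} & $1-\widetilde\Theta(\eps)$ & general & $1-\eps$ & $\widetilde O(\eps^{-4})$\\
\hline
Theorem~\ref{thm:main} & any $\alpha$ & general & $\alpha-\eps$ & $\Lambda^{O(1)}\le 2^{O(1/\eps)}$\\
\hline
\end{tabular}
\caption{Fully dynamic reductions from MWM to MCM. Tildes hide powers of $\log(1/\eps)$.}
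\label{tab:prior}
\end{table}

\paragraph{Our Contribution}
For $\alpha\in(0,1]$ and $\eps\in(0,1/2]$, define
\begin{equation}\label{eq:Lambda}
\delta=\max\{1-\alpha,\eps\},\qquad \Lambda=(2/\delta)^{\delta/\eps}.
\end{equation}
We always have $2/\eps\le\Lambda\le 4^{1/\eps}$, and $\Lambda=\poly(1/\eps)$ when $\alpha\ge 1-O(\eps)$.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:main-informal}
A fully dynamic $\alpha$-approximate MCM algorithm for \textbf{bipartite} graphs with amortized update time $\U(n,m)$ yields a fully dynamic $(\alpha-\eps)$-approximate MWM algorithm for \textbf{general} graphs with amortized update time $K\cdot\U(Kn,Km)$, where $K=\Lambda^{O(1)}$. The reduction is deterministic, and it also applies to algorithms that assume an oblivious adversary.
\end{theorem}

For fully dynamic algorithms, this settles the first problem of \cite{BCDLST25} at every ratio. In general graphs it raises the best black-box ratio from $\frac23\alpha$ to $\alpha$. In bipartite graphs it lowers the overhead for constant $\alpha$ from $\eps^{-O(1/\eps)}\log n$ to $2^{O(1/\eps)}$. When the weights lie in $[1,\rho]$, the overhead is only $O(\rho^2\eps^{-12})$ for every $\alpha$ (Theorem~\ref{thm:bounded}). In particular, unweighted matching in general graphs reduces to the bipartite case at every ratio with $\poly(1/\eps)$ overhead.

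We also show that the second problem of \cite{BCDLST25} cannot be solved by reductions of the usual kind. Call a reduction \emph{local} if it replaces each edge by a gadget that depends only on the edge's weight, until the unweighted algorithm has reported that edge. It may be adaptive and may add arbitrary auxiliary edges.

\begin{theorem}[Informal version of Theorem~\ref{thm:lower}]
A local reduction that turns ratio $\alpha$ into ratio $\alpha-\eps$ needs gadgets with $2^{\alpha(1-\alpha)/(4\eps)-3}$ edges, even in bipartite graphs.
\end{theorem}

Thus $2^{\Theta(1/\eps)}$ is the right gadget size for local reductions at every constant $\alpha\in(0,1)$. Finally, a variant of our reduction applies to incremental algorithms and gives the following.

\begin{theorem}[Informal version of Corollary~\ref{cor:incremental}]\label{thm:inc-informal}
There is a deterministic incremental $(1-\eps)$-approximate MWM algorithm for general graphs with amortized update time $\poly(1/\eps)$.
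\end{theorem}

\paragraph{Techniques}
The reductions of \cite{BC26,Che26b} switch vertices on and off by attaching auxiliary edges. This works only when the given algorithm is nearly exact, because an $\alpha$-approximate algorithm may lose a $1-\alpha$ fraction of the auxiliary edges as well. We add no auxiliary edges. Instead we run several copies of the algorithm, and each copy sees reduced weights on edges that earlier copies have reported. These reductions in weight, which we call \emph{penalties}, are chosen by online gradient descent \cite{Zin03}.

Moving odd-set constraints into the objective and calling a bipartite solver is an idea of Ahn and Guha \cite{AG11,AG14}, who use it to compute $(1-\eps)$-approximations. What is new here is that the penalties are learned edge by edge, in a number of rounds independent of $n$, and that the ratio of the solver is preserved whatever it is. To handle large weights we prove a version of the matching composition lemma of \cite{BCDLST25} for arbitrary ratios. Its exchange argument follows \cite{BCDLST25,Che26a}, with a finer account of the losses.

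\paragraph{Limitations of Our Reduction}
For $\alpha=1-O(\eps)$, our polynomial has much higher degree than that of \cite{Che26b}. In that regime the only gain in the fully dynamic model is that we accept algorithms that assume an oblivious adversary. Our time bounds are amortized, and the given algorithm must maintain a matching rather than only its size. We do not treat decremental algorithms in general graphs. The lower bound restricts local reductions, not dynamic algorithms in general.

\paragraph{Overview of the Paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} explains the approach and states two structural lemmas, which are proved in Section~\ref{sec:lemmas}. Section~\ref{sec:framework} builds the reductions, Section~\ref{sec:applications} applies them, and Section~\ref{sec:open} lists open problems. The lower bound is in Appendix~\ref{sec:lower}.

\subsection{Applications}

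Theorem~\ref{thm:main-informal} carries the bipartite bounds of Behnezhad and Khanna \cite{BK22} over to weighted general graphs. For fixed $\eps$, and up to polylogarithmic factors in the update time, we obtain:
\begin{enumerate}
\item ratio $0.612-\eps$ in time $m^{1/6}$, and ratio $0.563-\eps$ in time $m^{1/8}$. The ratios proved in \cite{BK22} for \emph{unweighted} general graphs at these (worst-case) update times are $0.609-\eps$ and $0.532-\eps$;
\item ratio $1/2+\Omega_\eta(1)$ in time $m^{\eta}$, for every $\eta>0$. To our knowledge, the fastest earlier algorithm that beats $1/2$ in weighted general graphs takes time about $m^{1/4}$ \cite{BDL21}.
\end{enumerate}
For incremental $(1-\eps)$-approximate matching in general graphs, the earlier bounds are amortized time $\eps^{-O(1/\eps)}$ without weights \cite{GLSSS19} and total time $O((m\eps^{-3}+n\eps^{-6})\log^3n)$ with weights \cite{Che26b}. Theorem~\ref{thm:inc-informal} appears to be the first bound that is both polynomial in $1/\eps$ and independent of $n$, even without weights. Its exponent of $1/\eps$ is larger than in \cite{Che26b}.

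\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notation}
We write $[k]=\{1,\dots,k\}$, use $\oplus$ for symmetric difference, and take logarithms to base $2$. The function $f(x)=x\log(2/x)$ is concave, is below $2$, increases on $(0,1/2]$, and has $f(1/2)=f(1)$. Hence $f(\eps)\le f(\delta)\le2$, which gives the bounds on $\Lambda$ stated after~\eqref{eq:Lambda}.

\paragraph{Graphs and Matchings}
Graphs are simple. We identify a subgraph with its edge set and a matching with its indicator vector. For edge weights $c\ge0$, let $\mu_c(H)$ be the largest $c$-weight of a matching in $H$, and let $\mu(H)$ be the largest size of one. A \emph{fractional matching} is a vector $x\ge0$ on the edges with $\sum_{e\ni v}x(e)\le1$ for all vertices $v$. No odd-set constraints are imposed on it.

\begin{fact}[Edmonds \cite{Edm65}; Egerv\'ary, see \cite{Sch03}]\label{fact:dual}
For every graph $H$ with weights $w\ge0$ there are $y_v\ge0$ for the vertices and $z_B\ge0$ for the odd vertex sets $B$ with $|B|\ge3$ such that
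\[
y_u+y_v+\sum_{B\ni u,v}z_B\ge w(uv)\quad\text{for all }uv\in H,
\qquad
\sum_v y_v+\sum_B z_B\frac{|B|-1}{2}=\mu_w(H).
\]
If $H$ is bipartite and $w$ is integral, one can take $z=0$ and $y$ integral.
\end{fact}

A fractional matching has total value at most $|B|/2\le\frac32\cdot\frac{|B|-1}2$ on the edges inside $B$. So Fact~\ref{fact:dual} gives
\begin{equation}\label{eq:gap}
w\cdot x\le\tfrac32\,\mu_w(H)\quad\text{for every fractional matching $x$ of $H$.}
\end{equation}

\begin{fact}[\cite{DP14}]\label{fact:DP}
A $(1-\gamma)$-approximate MWM of an $m$-edge graph can be found deterministically in time $O(m\gamma^{-1}\log\gamma^{-1})$.
\end{fact}

\paragraph{Weight Intervals}
For an interval $I$, the subgraph $G_I$ consists of the edges whose weight is in $I$.

\paragraph{Computational Model}
We use the word RAM. Dynamic graphs start with no edges, $m$ bounds the number of edges at any time, and a deletion comes with a pointer to the edge. A dynamic algorithm keeps its matching in a list that can be read without affecting the algorithm. It has \emph{initialization time $\I(n)$} and \emph{update time $\U(n,m)$} if any $j$ updates take total time $\I(n)+j\cdot\U(n,m)$. These functions are nondecreasing and at least $1$. The guarantees of a randomized algorithm hold with high probability over update sequences of polynomial length.

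\section{Technical Overview}\label{sec:overview}

\subsection{Unfolding and the Factor \texorpdfstring{$2/3$}{2/3}}

Suppose the weights are small integers. Running the given algorithm on an unfolding of $G$ (Section~\ref{sec:unfold}) produces a \emph{fractional} matching $x$ with $w\cdot x\approx\alpha\mu_w(G)$. The support of $x$ may consist of triangles with value $1/2$ on each edge. It then contains an integral matching of only $2/3$ of this weight. The algorithm has met its guarantee by using odd cycles, and nothing makes it look at the rest of the graph.

\subsection{Leveraging Sparse Weight Changes: the Penalty Learning Lemma}

A \emph{penalty} is a vector $p$ on the edges with $0\le p\le w$. Every penalty satisfies
\begin{equation}\label{eq:split}
\mu_w(G)\le\mu_{w-p}(G)+\mu_p(G).
\end{equation}
If $p$ has sparse support, we can afford to handle the last term by a static computation, which gives a nearly optimal matching $N$ for the weights $p$. We can also afford to switch the dynamic algorithm to the weights $w-p$, which gives an $\alpha$-approximate fractional matching $x$ for those weights. By~\eqref{eq:split}, the quantity $(w-p)\cdot x+p(N)$ is then at least about $\alpha\mu_w(G)$, \emph{whatever $p$ is}. The next lemma chooses a short sequence of penalties for which this quantity is, on average, realized by an integral matching.

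\begin{lemma}[Penalty Learning Lemma]\label{lem:penalty}
Let $\gamma\in(0,1]$, let $T\ge\gamma^{-3}$ be an integer, and let $G$ have positive weights $w$. Set $p_1=0$. For $t\in[T]$, let $x_t$ be any fractional matching, let $N_t\subseteq\supp(p_t)$ be any matching, and set
\begin{equation}\label{eq:update}
p_{t+1}(e)=\text{the point of $[0,w(e)]$ nearest to }\ p_t(e)+\gamma\,w(e)\bigl(x_t(e)-N_t(e)\bigr).
\end{equation}
Then $S=\bigcup_{t}\supp(x_t)$ contains the support of every $p_t$, and
\[
\frac1T\sum_{t\in[T]}\Bigl((w-p_t)\cdot x_t+p_t(N_t)\Bigr)\le(1+4\gamma)\,\mu_w(S).
\]
\end{lemma}

The lemma does not mention $\alpha$, and this is why the ratio is preserved. Odd sets appear only in its proof; the algorithm never looks for one.

\subsection{Matching Composition at an Arbitrary Ratio}

To reduce large weights to small ones, fix integers $L\ge1$ and $d\ge0$. For $s\in\Z$, the $s$-th \emph{core} is the interval $[2^s,2^{s+L})$, and the $s$-th \emph{window} is the graph
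\[
G_s=G_{[2^{s-d},\,2^{s+L+d})}.
\]

\begin{lemma}[Composition Lemma]\label{lem:composition}
Let $\beta\in[0,1]$, and for each $s\in\Z$ let $M_s$ be any $\beta$-approximate MWM of $G_s$. Then
\[
\mu_w\Bigl(\bigcup_s M_s\Bigr)\ge\Bigl(\beta-\frac{(1-\beta)(2d+8)+2^{4-d}}{L}\Bigr)\mu_w(G).
\]
\end{lemma}

The cost of overlapping windows is multiplied by $1-\beta$, and the cost of cutting alternating paths is divided by $L$. Balancing the two with $d\approx\log(1/\delta)$ gives windows whose weights span a factor $\Lambda^{O(1)}$.

\subsection{Algorithmic Framework}

In each window we run $T$ copies of the given algorithm, one for each round of Lemma~\ref{lem:penalty}. Every so often we recompute the penalties and extract a matching from $S$. Only edges of $S$ are penalized, so this costs little compared with the number of updates for which the new matching stays good. The matchings of the windows are then merged by two subroutines from \cite{BCDLST25}.

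\section{Penalty Learning and Composition Lemmas}\label{sec:lemmas}

\subsection{Penalty Learning}

We first show that one fixed penalty of small total size works against all fractional matchings. As in \cite{AG11,AG14}, the reason is that only small odd sets matter.

\begin{lemma}\label{lem:comparator}
Let $S$ be a graph with positive weights $w$, and let $\gamma\in(0,1]$. There is a penalty $q$ on $S$ such that $\sum_e q(e)\le2\mu_w(S)/\gamma$ and
\[
(w-q)\cdot x+q(N)\le(1+\gamma)\,\mu_w(S)
\]
for every fractional matching $x$ and every matching $N$ of $S$.
\end{lemma}

\begin{proof}
Take $y,z$ from Fact~\ref{fact:dual}. Call an odd set $B$ \emph{small} if $|B|-1\le1/\gamma$, and \emph{large} otherwise. Define
\[
q(uv)=\min\Bigl\{w(uv),\sum_{\text{small }B\ni u,v}z_B\Bigr\},\qquad
y'_v=y_v+\frac12\sum_{\text{large }B\ni v}z_B.
\]
A set $B$ spans at most $|B|\cdot\frac{|B|-1}2$ edges. So $\sum_eq(e)\le(1+1/\gamma)\mu_w(S)\le2\mu_w(S)/\gamma$.

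Every edge satisfies $w(uv)-q(uv)\le y'_u+y'_v$, and every large set satisfies $|B|\le(1+\gamma)(|B|-1)$. Therefore
\[
(w-q)\cdot x\le\sum_vy'_v\le\sum_vy_v+(1+\gamma)\sum_{\text{large }B}z_B\frac{|B|-1}2.
\]
The matching $N$ has at most $(|B|-1)/2$ edges inside $B$, so $q(N)\le\sum_{\text{small }B}z_B(|B|-1)/2$. Adding the two bounds proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:penalty}]
If $e\notin S$ and $p_t(e)=0$, then $x_t(e)=N_t(e)=0$ and hence $p_{t+1}(e)=0$. By induction, all $p_t$ and $N_t$ are supported on $S$. Write $\mu=\mu_w(S)$, take $q$ from Lemma~\ref{lem:comparator}, and put
\[
g_t=x_t-N_t,\qquad \Psi_t=\sum_{e\in S}\frac{(p_t(e)-q(e))^2}{w(e)}.
\]
Since $q\le w$, we have $\Psi_1\le\sum_eq(e)\le2\mu/\gamma$. Since $g_t(e)^2\le x_t(e)+N_t(e)$, inequality~\eqref{eq:gap} gives $\sum_ew(e)g_t(e)^2\le\frac52\mu$.

Moving to the nearest point of $[0,w(e)]$ does not increase the distance to $q(e)$. Hence
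\[
\Psi_{t+1}\le\Psi_t-2\gamma\,(q-p_t)\cdot g_t+\tfrac52\gamma^2\mu.
\]
Sum over $t$ and use $\Psi_{T+1}\ge0$ and $T\ge\gamma^{-3}$:
\[
\frac1T\sum_t(q-p_t)\cdot g_t\le\frac{\mu}{\gamma^2T}+\frac54\gamma\mu\le\frac94\gamma\mu.
\]
Finally,
\[
(w-p_t)\cdot x_t+p_t(N_t)=\bigl[(w-q)\cdot x_t+q(N_t)\bigr]+(q-p_t)\cdot g_t,
\]
and the bracket is at most $(1+\gamma)\mu$ by Lemma~\ref{lem:comparator}. Averaging over $t$ completes the proof.
\end{proof}

\subsection{Composition}

Let $R=L+2d$, so the weights in a window span a factor $2^R$. For $i\in\Z$, let $\nu_i=\mu(G_{[2^i,\infty)})$ and $a_i=2^i\nu_i$. We will express all losses through the numbers $a_i$.

\begin{lemma}\label{lem:sums}
We have $\sum_{i\in\Z}a_i\le4\mu_w(G)$ and $\sum_{s\in\Z}\mu_w(G_s)\le(R+8)\mu_w(G)$.
\end{lemma}

\begin{proof}
Let $M$ be the greedy matching that scans the edges by decreasing weight. Its edges of weight at least $2^i$ form a maximal matching of $G_{[2^i,\infty)}$, so there are at least $\nu_i/2$ of them. Hence $\sum_ia_i\le2\sum_{e\in M}\sum_{i:2^i\le w(e)}2^i\le4w(M)$.

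For the second bound, fix a residue $r$ modulo $R$. The windows with $s\equiv r$ have disjoint weight ranges. Go through them from heaviest to lightest, and add to a growing matching those edges of an MWM of $G_s$ that do not touch it. When we reach $G_s$, the growing matching has at most $\nu_{s+L+d}$ edges. So we reject at most $2\nu_{s+L+d}$ edges, each lighter than $2^{s+L+d}$. This shows that
\[
\sum_{s\equiv r}\mu_w(G_s)\le\mu_w(G)+2\sum_{s\equiv r}a_{s+L+d}.
\]
Now sum over the $R$ residues and apply the first bound.
\end{proof}

\begin{lemma}[Substitution]\label{lem:substitution}
Let $A$ be a matching of $G$ and $B$ a matching of $G_s$. There is a matching $A'\subseteq A\cup B$ such that every edge of $A'$ with weight in the $s$-th core belongs to $B$, and
\[
w(A')\ge w(A)-\bigl(\mu_w(G_s)-w(B)\bigr)-2^{1-d}(a_s+a_{s+L+d}).
\]
\end{lemma}

\begin{proof}
Split $A$ into $A^-$, $A^0$ and $A^+$, the edges below, inside and above the weight range of $G_s$. Let $F$ be the set of edges of $A\setminus B$ with weight in the core. Then $F\subseteq A^0\oplus B$, $|F|\le\nu_s$, and $|A^+|\le\nu_{s+L+d}$.

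\emph{Step 1: separate $F$ from the heavy edges.} An endpoint $v$ of an edge of $A^+$ is not covered by $A^0$. So in $A^0\oplus B$ it is isolated or is the end of a path. Walk along this path from $v$ and mark the first edge of $F$, if there is one. Do this for every such $v$, and let $A^1$ be $A^0$ without the marked edges. The marked edges weigh at most $2\nu_{s+L+d}\cdot2^{s+L}=2^{1-d}a_{s+L+d}$ in total.

\emph{Step 2: exchange.} Let $C$ be the union of the components of $A^1\oplus B$ that contain an edge of $F$. By Step 1, no edge of $A^+$ touches $C$. Both $A^1\oplus C$ and $B\oplus C$ are matchings of $G_s$, and the first contains no edge of $F$. Moreover,
\[
w(A^1)-w(A^1\oplus C)=w(B\oplus C)-w(B)\le\mu_w(G_s)-w(B).
\]

\emph{Step 3: remove conflicting light edges.} An endpoint of an edge of $A^-$ is not covered by $A^1$, so it can lie in $C$ only as the end of a path. As $C$ has at most $\nu_s$ components, at most $2\nu_s$ edges of $A^-$ touch $C$. They weigh at most $2\nu_s\cdot2^{s-d}=2^{1-d}a_s$ in total.

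Let $A'$ consist of $A^+$, of $A^1\oplus C$, and of the edges of $A^-$ that do not touch $C$. This is a matching contained in $(A\setminus F)\cup B$, and the three steps account for all of its loss.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:composition}]
Let $S=\bigcup_sM_s$, and fix a residue $r$ modulo $L$. The cores with $s\equiv r$ partition the positive reals. Start from an MWM of $G$, and apply Lemma~\ref{lem:substitution} with $B=M_s$ for each of these cores that contains an edge weight. Step $s$ removes all edges outside $S$ from its core, and no step adds an edge outside $S$. So the final matching lies in $S$, and
\[
\mu_w(S)\ge\mu_w(G)-\sum_{s\equiv r}\Bigl((1-\beta)\mu_w(G_s)+2^{1-d}(a_s+a_{s+L+d})\Bigr).
\]
Average over the $L$ residues and apply Lemma~\ref{lem:sums}:
\[
\mu_w(S)\ge\Bigl(1-\frac{(1-\beta)(L+2d+8)+2^{4-d}}{L}\Bigr)\mu_w(G).
\]
This is the stated bound.
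\end{proof}

\section{Framework}\label{sec:framework}

Sections~\ref{sec:unfold}--\ref{sec:incremental} treat weights in $[1,\rho]$ for an integer $\rho$. Section~\ref{sec:together} removes this restriction. The given $\alpha$-approximate MCM algorithm for bipartite graphs is called $\A$. We assume $\alpha>\eps$, since otherwise the empty matching is $(\alpha-\eps)$-approximate.

\subsection{Unfolding with Penalties}\label{sec:unfold}

Set
\[
k=\lceil10/\eps\rceil,\qquad\gamma=1/k,\qquad T=k^3,\qquad D=2k^2\rho.
\]
Replace each weight $w(e)$ by $2k\lfloor kw(e)\rfloor$, which lies between $(1-\gamma)2k^2w(e)$ and $2k^2w(e)$. It suffices to be $(\alpha-9\gamma)$-approximate for the new weights. So until Section~\ref{sec:together}, \emph{all weights are positive multiples of $2k$ and are at most $D$}.

We use the unfolding of \cite{KLST01}, applied to the bipartite double cover. Given a graph $H$ with weights $c$ in $\{0,\dots,D\}$, the unweighted bipartite graph $\phi(H,c)$ has vertices $v^i_{\mathrm L}$ and $v^i_{\mathrm R}$ for every vertex $v$ and every $i\in[D]$. Each edge $uv$ gives rise to the $2c(uv)$ edges
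\[
u^i_{\mathrm L}v^{j}_{\mathrm R}\quad\text{and}\quad v^i_{\mathrm L}u^{j}_{\mathrm R}\qquad(i,j\ge1,\ i+j=c(uv)+1).
\]
The following is the refolding step of \cite{BDL21} in the form we need.

\begin{lemma}\label{lem:refold}
We have $2\mu_c(H)\le\mu(\phi(H,c))\le3\mu_c(H)$. From a matching $P$ of $\phi(H,c)$ one can compute, in time $O(|P|k\log k)$, a half-integral fractional matching $x$ of $H$ with $|\supp(x)|\le|P|$ and $c\cdot x\ge(1-\gamma)|P|/2$.
\end{lemma}

\begin{proof}
A matching of $H$ unfolds into pairwise disjoint edges, which gives the first inequality. Given $P$, let $B$ be the bipartite graph that has an edge $u_{\mathrm L}v_{\mathrm R}$ of weight $c(uv)$ whenever $P$ has an edge $u^i_{\mathrm L}v^j_{\mathrm R}$. Take an integral optimal dual $y$ for $B$ from Fact~\ref{fact:dual}. An edge $u^i_{\mathrm L}v^j_{\mathrm R}$ of $P$ has $i\le y_{u_{\mathrm L}}$ or $j\le y_{v_{\mathrm R}}$, since otherwise $i+j\ge c(uv)+2$. So $P$ has a vertex cover of size at most $\sum y=\mu_c(B)$, and $|P|\le\mu_c(B)$.

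A matching of $B$ defines a fractional matching $x$ of $H$ with half its weight: let $x(uv)$ be half the number of the edges $u_{\mathrm L}v_{\mathrm R}$ and $v_{\mathrm L}u_{\mathrm R}$ that it contains. By~\eqref{eq:gap}, $\mu_c(B)\le3\mu_c(H)$, which gives the second inequality. Applying Fact~\ref{fact:DP} to $B$ gives the required $x$.
\end{proof}

Both of our algorithms perform \emph{runs} of $T$ rounds, starting from $p_1=0$. \emph{Round $t$} works on a graph $H\subseteq G$ that contains $\supp(p_t)$, and it has three steps.
\begin{enumerate}
\item Compute a $(1-\gamma)$-approximate MWM $N_t$ of $\supp(p_t)$ for the weights $p_t$.
\item Obtain a matching $P_t$ of $\phi(H,w-p_t)$ from a copy of $\A$. Its \emph{score} is $|P_t|/2+p_t(N_t)$.
\item Compute $x_t$ from $P_t$ by Lemma~\ref{lem:refold}, and compute $p_{t+1}$ by~\eqref{eq:update}.
\end{enumerate}
The \emph{result} of the run is a $(1-\gamma)$-approximate MWM of $S=\bigcup_t\supp(x_t)$ for the weights $w$. Because $w(e)$ is a multiple of $2k$ and $x_t$ is half-integral, all penalties are integers. So the unfolded graphs are well defined.

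\begin{lemma}\label{lem:score}
\textup{(a)} An $\alpha$-approximate matching of $\phi(H,w-p_t)$ has score at least $(1-\gamma)\alpha\,\mu_w(H)$.

\textup{(b)} If $P_1,\dots,P_T$ all have score at least $\tau$, the result of the run has weight at least $(1-6\gamma)\tau$.
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:refold}, the score is at least $\alpha\mu_{w-p_t}(H)+(1-\gamma)\mu_{p_t}(H)$. Now use~\eqref{eq:split}.

(b) By Lemma~\ref{lem:refold}, $(w-p_t)\cdot x_t+p_t(N_t)\ge(1-\gamma)\tau$ for all $t$. By Lemma~\ref{lem:penalty}, the result has weight at least $(1-\gamma)^2\tau/(1+4\gamma)\ge(1-6\gamma)\tau$.
\end{proof}

\subsection{Fully Dynamic Reduction for Bounded Weights}

\begin{theorem}\label{thm:bounded}
Let $\A$ be fully dynamic, with initialization time $\I(n)$ and update time $\U(n,m)$. Then there is a fully dynamic $(\alpha-\eps)$-approximate MWM algorithm for general graphs with weights in $[1,\rho]$. It has initialization time $O(\eps^{-3})(\I(2Dn)+n)$ and update time
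\[
O(\rho^2\eps^{-12})\cdot\U(2Dn,2Dm),\qquad\text{where }D=O(\rho\eps^{-2}).
\]
It is deterministic if $\A$ is. Otherwise it is correct against the same adversary, oblivious or adaptive, as $\A$.
\end{theorem}

\begin{proof}
We keep independent copies $\A_1,\dots,\A_T$ of $\A$. Copy $\A_t$ has a stored penalty $\pi_t$ and runs on $\phi(G,w-\pi_t)$. Each update to $G$ is passed to every copy as at most $2D$ updates. A new edge has stored penalty $0$, and a deleted edge is removed from the output $M$.

Time is divided into phases, the first of which has one update. At the end of each phase we \emph{rebuild}, which means that we perform a run with $H=G$. In round $t$ we change $\pi_t$ to $p_t$, by deleting and reinserting in $\A_t$ the unfolded edges of each $e\in\supp(\pi_t)\cup\supp(p_t)$. We then let $P_t$ be the matching of $\A_t$. The result of the run becomes $M$, and the next phase has
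\[
\ell=\Bigl\lfloor\frac{\gamma|P_1|}{3D}\Bigr\rfloor+1
\]
updates.

\emph{Approximation.} Let $\mu_0$ be the value of $\mu_w(G)$ at a rebuild. By Lemma~\ref{lem:score}, the new $M$ has weight at least $(1-7\gamma)\alpha\mu_0$. By Lemma~\ref{lem:refold}, $|P_1|\le3\mu_0$. So $M$ is used for at most $\ell-1\le\gamma\mu_0/D$ further updates, each of which changes $w(M)$ and $\mu_w(G)$ by at most $D$. Throughout the phase the ratio is at least $(\alpha-8\gamma)/(1+\gamma)\ge\alpha-9\gamma$.

\emph{Time.} Consider a phase of length $\ell$, and let $\mu_0$ and $\mu_1$ be the optimum at its start and at its end. Since $p_1=0$, we have $|P_1|\ge2\alpha\mu_0\ge2\gamma\mu_0$ at the start. Hence $\mu_0=O(Dk^2\ell)$, and $\mu_1\le\mu_0+D\ell=O(Dk^2\ell)$.

In both of the rebuilds that bound the phase, every $P_t$ therefore has $O(Dk^2\ell)$ edges, and $S$ has $O(TDk^2\ell)$ edges. The old and the new penalties are supported on these two sets $S$. Changing the penalty of one edge in one copy takes at most $4D$ updates. So the rebuild that ends the phase makes $O(T^2D^2k^2\ell)$ updates to the copies. Its remaining work consists of $O(T)$ static computations on $O(TDk^2\ell)$ edges each, and fits within the same bound. The amortized cost is $O(T^2D^2k^2)=O(\rho^2k^{12})$ updates of $\A$ per update of $G$.

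\emph{Adversary.} The reduction makes no random choices, so the deterministic and adaptive cases are immediate. Suppose the updates to $G$ are fixed in advance. The copy $\A_1$ always runs on $\phi(G,w)$, and it alone determines when rebuilds happen. The penalty $p_t$ depends only on $P_1,\dots,P_{t-1}$. Thus the input of $\A_t$ is a function of the updates to $G$ and the random bits of $\A_1,\dots,\A_{t-1}$. It is independent of the bits of $\A_t$, so each copy faces an oblivious adversary. A union bound over the copies finishes the proof.
\end{proof}

\begin{remark}\label{rem:bipartite}
If $G$ is bipartite, one round is enough, because then $\mu_w(\supp(x_1))\ge w\cdot x_1$. No penalty is ever applied, and $\A_1$ receives updates only of the type that $G$ receives. So for bipartite inputs the reduction also preserves incremental and decremental algorithms, as those of \cite{BDL21,BCDLST25} do.
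\end{remark}

\subsection{Incremental Reduction for Bounded Weights}\label{sec:incremental}

Raising a penalty requires deletions, so an incremental algorithm has to be restarted in every round. Two observations keep this cheap. A single run can be spread over time, with each round waiting until its score reaches a target. Also, an edge can be forgotten once the optimum has grown well beyond its value at the time the edge arrived.

\begin{theorem}\label{thm:bounded-inc}
Let $\A$ be deterministic and incremental, with total time $(n+m)\,\U(n,m)$ including initialization. Then there is a deterministic incremental $(\alpha-\eps)$-approximate MWM algorithm for general graphs with weights in $[1,\rho]$ whose total time is $\poly(\rho/\eps)\cdot m\cdot\U(2Dn,2Dm)+O(n)$.
\end{theorem}

\begin{proof}
For $j\ge0$ define the target $\tau_j=\bigl(1+\gamma\,(j\bmod k)\bigr)2^{\lfloor j/k\rfloor-1}$. Then $\tau_0=1/2$, $\tau_j<\tau_{j+1}\le(1+\gamma)\tau_j$, and $\tau_{j+k}=2\tau_j$. It follows that $\sum_{i<j}\tau_i\le2k\tau_j$. Let $h=k\lceil\log(2k^2)\rceil$, so that
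\begin{equation}\label{eq:old}
\sum_{i<j-h}\tau_i\le\gamma\tau_j.
\end{equation}

The algorithm works in epochs $j=0,1,\dots$, and each epoch is one run. When an insertion has been fully processed, we \emph{stamp} its edge with the number of the epoch that is current at that moment. In epoch $j$, the graph $H$ consists of the edges with stamp at least $j-h$, together with the edge being processed, if any. So $H$ only grows during an epoch.

In round $t$ we compute $N_t$, start a new copy of $\A$, and load $\phi(H,w-p_t)$ into it. While the score of its matching is below $\tau_j$, the algorithm is \emph{idle}: it waits for the next edge, gives it penalty $0$, and inserts its unfolded edges into the copy. As soon as the score is at least $\tau_j$, we take the current matching as $P_t$, finish the round, and start the next one. After round $T$, the result of the run becomes the output $M$ and epoch $j+1$ begins. An insertion is fully processed when the algorithm is idle again.

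\emph{Approximation.} Put $\alpha'=(1-\gamma)\alpha$. By Lemma~\ref{lem:score}(a), $\mu_w(H)<\tau_j/\alpha'$ whenever the algorithm is idle in epoch $j$. At the last idle moment of epoch $i$, all edges with stamp $i$ are in $H$. So these edges contain no matching heavier than $\tau_i/\alpha'$. With~\eqref{eq:old}, this gives
\[
\mu_w(G)\le\mu_w(H)+\sum_{i<j-h}\tau_i/\alpha'\le(1+\gamma)\tau_j/\alpha'
\]
whenever the algorithm is idle in epoch $j$. If $j\ge1$, Lemma~\ref{lem:score}(b) gives $w(M)\ge(1-6\gamma)\tau_{j-1}$, and hence
\[
w(M)\ge\frac{(1-6\gamma)(1-\gamma)}{(1+\gamma)^2}\,\alpha\,\mu_w(G)\ge(\alpha-9\gamma)\mu_w(G).
\]
If $j=0$, the score is a multiple of $1/2$ below $\tau_0$, so it is $0$. Then $G=H$ has no edges, by Lemma~\ref{lem:score}(a).

\emph{Time.} If epoch $j$ is completed, then $(1-6\gamma)\tau_j\le\mu_w(G)\le mD$. So there are $J=O(k\log(mD))$ epochs. Let $m_j$ be the final size of $H$ in epoch $j$. This graph consists of edges with stamps in $[j-h,j]$ and at most one more edge. Hence $\sum_jm_j\le(h+1)m+J$.

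To avoid paying for $n$ vertices in each round, we give the copy of $\A$ room for only $\min\{n,2b\}$ vertices of $G$, where $b$ is the least power of two with $b\ge|H|$. Vertices are assigned to these slots as they appear. When $b$ doubles, we reload the copy. By a geometric sum, the copies used in one round of epoch $j$ take time $O(D(m_j+1))\cdot\U(2Dn,2Dm)$. The static computations of the round take time $O(D(m_j+1)k\log k)$. Summing over the $T$ rounds of all epochs gives the stated bound.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

To merge the windows we use two deterministic subroutines. Both assume weights in $[1,\poly(n)]$.

\begin{fact}[{\cite[Section 5.1]{BCDLST25}}]\label{fact:census}
Let $\theta\le1/2$, and let $[\ell_i,r_i)$ be $O(\log n)$ intervals with $\ell_{i+1}\ge r_i/\theta$. Let $M_i\subseteq G_{[\ell_i,r_i)}$ be matchings that undergo insertions and deletions. One can maintain a matching in $\bigcup_iM_i$ of weight at least $(1-4\theta)\sum_iw(M_i)$, using $O(1)$ time and making $O(1)$ changes per update.
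\end{fact}

\begin{fact}[{\cite[Section 5.5.1]{BCDLST25}}]\label{fact:degree}
In a fully dynamic graph of maximum degree at most $\Delta$, one can maintain a $(1-\eps)$-approximate MWM in amortized time $\Delta\cdot\poly(1/\eps)$ per update.
\end{fact}

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1]$ and $\eps\in(0,1/2]$, and let $\A$ be an $\alpha$-approximate MCM algorithm for bipartite graphs. There is a $K=\Lambda^{O(1)}$, with an absolute constant in the exponent, for which the following hold in general graphs with weights in $[1,\poly(n)]$.
\begin{enumerate}
\item If $\A$ is fully dynamic with initialization time $\I(n)$ and update time $\U(n,m)$, then there is a fully dynamic $(\alpha-\eps)$-approximate MWM algorithm with initialization time $O(K(\I(Kn)+n)\log n)$ and update time
\[
O\bigl(K\cdot\U(Kn,Km)\bigr).
\]
It is deterministic if $\A$ is, and otherwise it is correct against the same adversary as $\A$.
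\item If $\A$ is deterministic and incremental with total time $(n+m)\,\U(n,m)$, then there is a deterministic incremental $(\alpha-\eps)$-approximate MWM algorithm with total time
\[
O\bigl(Km\cdot\U(Kn,Km)+Kn\log n\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u=\log(2/\delta)\ge1$, so that $\log\Lambda=\delta u/\eps\ge u$. Choose
\[
d=\lceil\log(1/\delta)\rceil\le u,\qquad L=\lceil144\log\Lambda\rceil,\qquad\beta=\alpha-\eps/4.
\]
Then $R=L+2d$ satisfies $144\log(2/\eps)\le R\le147\log\Lambda$. The algorithm has three layers.
\begin{enumerate}
\item[(i)] In each of the $O(\log n+R)$ windows whose range meets $[1,W]$, scale the weights into $[1,2^R]$. Maintain a $\beta$-approximate MWM $M_s$ of the window by Theorem~\ref{thm:bounded} or Theorem~\ref{thm:bounded-inc}, with $\rho=2^R$ and accuracy $\eps/4$.
\item[(ii)] For each residue $r$ modulo $2R$, the windows with $s\equiv r$ are separated by factors of $2^R$. Merge their matchings into one matching $C_r$ by Fact~\ref{fact:census}, with $\theta=2^{-R}$.
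\item[(iii)] The graph $C=\bigcup_rC_r$ has maximum degree at most $2R$. Output a $(1-\eps/4)$-approximate MWM of $C$, maintained by Fact~\ref{fact:degree}.
\end{enumerate}

\emph{Approximation.} Since $1-\beta\le2\delta$ and $2^{-d}\le\delta$,
\[
(1-\beta)(2d+8)+2^{4-d}\le20\delta u+16\delta\le36\,\eps\log\Lambda\le\eps L/4.
\]
So by Lemma~\ref{lem:composition}, $\bigcup_sM_s$ contains a matching of weight at least $(\beta-\eps/4)\mu_w(G)$. By Fact~\ref{fact:census} and Lemma~\ref{lem:sums}, the edges of $\bigcup_sM_s$ that are missing from $C$ weigh at most
\[
4\cdot2^{-R}\sum_sw(M_s)\le4\cdot2^{-R}(R+8)\,\mu_w(G)\le2^{-R/2}\mu_w(G)\le\frac\eps4\mu_w(G).
\]
Layer (iii) loses at most another $\frac\eps4\mu_w(G)$. The ratio is thus at least $\beta-3\eps/4=\alpha-\eps$.

\emph{Time.} Each edge lies in $R$ windows. Both $2^R$ and $1/\eps$ are at most $\Lambda^{O(1)}$, so layer (i) meets the stated bounds. The matchings $M_s$ are explicit, so the number of changes to them is at most the running time of layer (i). Each change causes $O(1)$ changes to $C$ and costs $R\cdot\poly(1/\eps)$ amortized time in layers (ii) and (iii). Setting up these two layers on an empty graph takes time $Kn\log n$. They are deterministic and pass nothing back to layer (i), so the claim about adversaries follows from Theorem~\ref{thm:bounded}.
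\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The Fully Dynamic Model}

\begin{fact}[{\cite[Theorem 1.1 and the remark after it]{BK22}}]\label{fact:BK}
For every integer $j\ge0$ and every $\eps>0$, a randomized fully dynamic algorithm maintains an $(\alpha_j-\eps)$-approximate MCM in bipartite graphs against an oblivious adversary, with update time $m^{1/(2j+2)}\poly(j,1/\eps,\log n)$. Here $\alpha_2\ge0.612$, $\alpha_3\ge0.563$, and $\alpha_j>1/2$ for every $j$.
\end{fact}

\begin{corollary}
For all fixed $j$ and $\eps$, a randomized fully dynamic algorithm maintains an $(\alpha_j-\eps)$-approximate MWM in general graphs against an oblivious adversary, with amortized update time $m^{1/(2j+2)}\poly(\log n)$. In particular, for every $\eta>0$ some constant ratio above $1/2$ is achievable in amortized time $m^\eta\poly(\log n)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}(1) to Fact~\ref{fact:BK}, using accuracy $\eps/2$ in both. The factor $K$ is a constant. For the last claim, take $j\ge1/\eta$ and $\eps<\alpha_j-1/2$.
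\end{proof}

\subsection{The Incremental Model}

\begin{fact}[\cite{BlK23}]\label{fact:BlK}
A deterministic incremental algorithm maintains a $(1-\eps)$-approximate MCM in bipartite graphs in total time $O(n\eps^{-6}+m\eps^{-5})$.
\end{fact}

\begin{corollary}\label{cor:incremental}
A deterministic incremental algorithm maintains a $(1-\eps)$-approximate MWM in general graphs in total time $(m+n\log n)\poly(1/\eps)$. For unweighted graphs the total time is $(m+n)\poly(1/\eps)$.
\end{corollary}

\begin{proof}
Use Fact~\ref{fact:BlK} with $\alpha=1-\eps/2$, so that $\U=O(\eps^{-6})$. Apply Theorem~\ref{thm:main}(2) with accuracy $\eps/2$, for which $\Lambda=4/\eps$. For unweighted graphs, apply Theorem~\ref{thm:bounded-inc} with $\rho=1$ instead.
\end{proof}

\section{Open Problems}\label{sec:open}

\begin{enumerate}
\item Can a reduction that is not local achieve $\poly(1/\eps)$ overhead for constant $\alpha$? For local reductions with $\alpha\ge1/2$, our upper and lower bounds still differ by a factor $\log(2/\delta)$ in the exponent.
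\item Our penalties depend on the edges that the given algorithm reports. Is there a ratio-preserving reduction for general graphs that uses only estimates of the matching size?
\item Can the reduction preserve worst-case update time, or decremental algorithms in general graphs?
\end{enumerate}

\begin{thebibliography}{BCD$^+$25}
\small
\bibitem[AG11]{AG11} K. J. Ahn and S. Guha. Laminar families and metric embeddings: Non-bipartite maximum matching problem in the semi-streaming model. arXiv:1104.4058, 2011.
\bibitem[AG14]{AG14} K. J. Ahn and S. Guha. Near linear time approximation schemes for uncapacitated and capacitated $b$-matching problems in nonbipartite graphs. \emph{SODA}, 2014.
\bibitem[BK22]{BK22} S. Behnezhad and S. Khanna. New trade-offs for fully dynamic matching via hierarchical EDCS. \emph{SODA}, 2022. arXiv:2201.02905.
\bibitem[BC26]{BC26} A. Bernstein and J. Chen. From unweighted to weighted dynamic matching in non-bipartite graphs: A low-loss reduction. \emph{SODA}, 2026. arXiv:2510.19049.
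\bibitem[BCD$^+$25]{BCDLST25} A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, and T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. \emph{SODA}, 2025. arXiv:2410.18936.
\bibitem[BDL21]{BDL21} A. Bernstein, A. Dudeja, and Z. Langley. A framework for dynamic matching in weighted graphs. \emph{STOC}, 2021.
\bibitem[BlK23]{BlK23} J. Blikstad and P. Kiss. Incremental $(1-\eps)$-approximate dynamic matching in $O(\poly(1/\eps))$ update time. \emph{ESA}, 2023.
\bibitem[Che26a]{Che26a} J. Chen. The power of local marginals: An $O(\eps^{-1})$-aspect-ratio reduction for dynamic weighted matching. arXiv:2608.27805, 2026.
\bibitem[Che26b]{Che26b} J. Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: A unified framework. arXiv:2611.02105, 2026.
\bibitem[DP14]{DP14} R. Duan and S. Pettie. Linear-time approximation for maximum weight matching. \emph{J. ACM}, 61(1), 2014.
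\bibitem[Edm65]{Edm65} J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards B}, 69, 1965.
\bibitem[GLS$^+$19]{GLSSS19} F. Grandoni, S. Leonardi, P. Sankowski, C. Schwiegelshohn, and S. Solomon. $(1+\eps)$-approximate incremental matching in constant deterministic amortized time. \emph{SODA}, 2019.
\bibitem[GP13]{GP13} M. Gupta and R. Peng. Fully dynamic $(1+\eps)$-approximate matchings. \emph{FOCS}, 2013.
\bibitem[KLST01]{KLST01} M.-Y. Kao, T. W. Lam, W.-K. Sung, and H.-F. Ting. A decomposition theorem for maximum weight bipartite matchings. \emph{SIAM J. Comput.}, 31(1), 2001.
\bibitem[Sch03]{Sch03} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem[SW17]{SW17} D. Stubbs and V. Vassilevska Williams. Metatheorems for dynamic weighted matching. \emph{ITCS}, 2017.
\bibitem[Zin03]{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}, 2003.
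\end{thebibliography}

\appendix
\section{Local Reductions Require Exponential Gadgets}\label{sec:lower}

Appendix C of \cite{BCDLST25} shows that composing $\alpha$-approximate matchings of weight windows requires windows of exponential width. We borrow its idea of giving every weight scale the same share of the optimum, and extend the conclusion to adaptive reductions with arbitrary gadgets. Like that result, ours concerns computing one matching in a fixed graph.

\begin{definition}
A \emph{local reduction} with gadget size $K$ and $Q$ queries receives a weighted bipartite graph $G$ with fixed left and right sides. Initially no edge is \emph{revealed}. The reduction makes $Q$ adaptive queries of the following form.
\begin{enumerate}
\item For each weight $a$ it chooses a set $P_a\subseteq\mathbb N\times\mathbb N$ of at most $K$ pairs.
\item It builds an unweighted graph $H$. For each unrevealed edge $uv$, with $u$ on the left, $H$ contains the \emph{gadget edges} $\{(u,i),(v,j)\}$ for $(i,j)\in P_{w(uv)}$. In addition, $H$ may contain any other vertices and edges.
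\item It receives an $\alpha$-approximate MCM of $H$. Every edge of $G$ that has a gadget edge in this matching becomes revealed.
\end{enumerate}
At the end the reduction outputs a matching of revealed edges.
\end{definition}

Weight windows combined with unfolding, as in \cite{GP13,BDL21,BCDLST25}, have this form. So does our reduction with one rebuild per window, since it penalizes only revealed edges.

\begin{theorem}\label{thm:lower}
Let $\alpha\in(0,1)$, let $K,Q\ge1$ be integers, and put $\Gamma=\lceil\log K\rceil+2$. There is a bipartite graph $G$ with weights in $[1,O(K^2)]$ on which the queries of any local reduction with gadget size $K$ and $Q$ queries can be answered so that its output has weight at most
\[
\Bigl(\alpha-\frac{\alpha(1-\alpha)}{4\Gamma}\Bigr)\mu_w(G).
\]
Consequently, ratio $\alpha-\eps$ requires $K\ge2^{\alpha(1-\alpha)/(4\eps)-3}$.
\end{theorem}

\begin{proof}
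Let $N=2\Gamma+1$, so that $(1+\frac1\Gamma)\frac N{N+1}=1+\frac1{2\Gamma}$. Choose a rational $\theta$ with
\begin{equation}\label{eq:theta}
\theta\le\frac{1-\alpha}{\alpha}\Bigl(1+\frac1\Gamma\Bigr)
\qquad\text{and}\qquad
\frac{\theta N}{N+1}\ge\frac{1-\alpha}{\alpha}\Bigl(1+\frac1{3\Gamma}\Bigr).
\end{equation}
Take an integer $s\ge4KQ$ such that $\theta s$ is an integer. Put $Z=2^{N+1}s$ and $s_j=2^{-j}Z$. The graph $G$ is the disjoint union of the following parts.
\begin{itemize}
\item For each $j\in[N+1]$, a \emph{block} with four groups $X_1,\dots,X_4$ of $s_j$ vertices each. The pairs $(X_1,X_2)$, $(X_2,X_3)$ and $(X_3,X_4)$ are completely joined by edges of weight $2^{j-1}$, $2^j$ and $2^{j-1}$, respectively.
\item For each $j\in[N]$, a set of $\theta s_j$ isolated \emph{hidden} edges of weight $2^j$.
\end{itemize}
The largest weight is $2^{N+1}=O(K^2)$. Block $j$ has optimum $Z$: a perfect matching between $X_2$ and $X_3$ attains this, and the dual with value $2^{j-1}$ on $X_2\cup X_3$ shows that it is optimal. Hence $\mu_w(G)=(N+1+\theta N)Z$.

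We show that every query can be answered without revealing a hidden edge. Each vertex of $G$ sees at most two weights, so one query reveals at most $2K$ of its edges. In each complete bipartite graph of block $j$, the unrevealed edges therefore always have minimum degree at least $s_j-2KQ\ge s_j/2$. By Hall's theorem they contain a perfect matching.

Fix a query. Let $g_j\in\{0,\dots,K\}$ be the size of a maximum matching in $P_{2^j}$, viewed as a bipartite graph. Put $f_j=2^{-j}g_j$ for $j\in[N]$, and $f_0=f_{N+1}=0$. Let $F=\sum_jf_j$, and let $f_{j^*}$ be a largest term. We claim that
\begin{equation}\label{eq:spread}
F\le\Gamma f_{j^*}.
\end{equation}
This is clear if $F=0$. Otherwise let $j_0$ be the first index with $f_{j_0}>0$, so that $f_{j^*}\ge2^{-j_0}$. The $\Gamma-1$ terms starting at $j_0$ are each at most $f_{j^*}$. The later terms sum to at most $K2^{-j_0-\lceil\log K\rceil}\le2^{-j_0}$. This proves~\eqref{eq:spread}.

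Let $H'$ be $H$ without the gadget edges of hidden edges. In block $j$, a perfect matching of the middle pair yields a matching in $H'$ of size $s_jg_j\ge Zf_j$. Perfect matchings of the two outer pairs yield one of size $2s_jg_{j-1}\ge Zf_{j-1}$. Use the first option for $j\le j^*$ and the second for $j>j^*$. Then
\[
\mu(H')\ge Z(F+f_{j^*})\ge\Bigl(1+\frac1\Gamma\Bigr)ZF.
\]
The gadget edges of the hidden edges have maximum matching size $\sum_j\theta s_jg_j=\theta ZF$. By~\eqref{eq:theta}, this is at most $\frac{1-\alpha}\alpha\mu(H')$. So $\mu(H)\le\mu(H')/\alpha$, and a maximum matching of $H'$ is a valid answer.

With these answers the output lies inside the blocks. By~\eqref{eq:theta}, its ratio is at most
\[
\frac{N+1}{N+1+\theta N}\le\frac{\alpha}{1+(1-\alpha)/(3\Gamma)}\le\alpha\Bigl(1-\frac{1-\alpha}{4\Gamma}\Bigr).
\]
The last claim of the theorem follows from $\Gamma\le\log K+3$.
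\end{proof}

\end{document}
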